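\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\form}{\mathcal{E}}
\newcommand{\hil}{\mathcal{H}}
\newcommand{\cds}{c_{d,s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Large charge fluctuations in Riesz gases]{Hole probabilities, overcrowding and the Jancovici--Lebowitz--Manificat law for long-range Riesz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

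\begin{abstract}
We study the gas of particles in $\R^d$ with pair interaction $|x|^{-s}$ and a uniform neutralising background, where $\max(0, d - 2) < s < d$. At every temperature, and for every thermodynamic limit point, we find the logarithmic asymptotics, with the exact constant, of the probability that a convex region of size $R$ carries an excess charge $q$ of either sign. The result holds when $|q|$ is much larger than $R^{\max(s, d - 1)}$, with an additional logarithm for $s = d - 1$. In particular, a ball of radius $R$ is empty with probability $\exp(-(c + o(1)) R^{2 d - s})$ for an explicit constant $c$.

The proof rests on two-sided estimates of the potential generated by the gas. They hold uniformly in an arbitrary container, and they imply that the free energy is a Lipschitz function of the background.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This article is concerned with the probability that a large region of a long-range Riesz gas contains far too many, or far too few, particles. For Coulomb gases, Jancovici, Lebowitz and Manificat~\cite{JLM} predicted that once the excess charge is much larger than the surface area, the logarithm of this probability is governed by the least electrostatic energy needed to produce the excess. Laws of this kind are known for the Ginibre ensemble (\cite{FL,Sh}), the one-dimensional log-gas (\cite{HV,VV}), the hierarchical Coulomb gas (\cite{NY}) and random complex zeros (\cite{NSV}); for overcrowding in Coulomb gases, see~\cite{Th1}. Much less is known about Riesz gases, whose potential theory is non-local; we refer to the survey~\cite{Le} and to~\cite{Bo,DV,LS1,PS}. As far as we know, in dimensions $d \ge 2$ even the order of the logarithm of the hole probability has been open. We prove the Jancovici--Lebowitz--Manificat law for super-Coulombic Riesz gases, with sharp constants, in all dimensions and at all temperatures.

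We fix $d \ge 1$, an inverse temperature $\beta > 0$, and exponents
\[
 \max(0, d - 2) < s < d , \qquad \alpha = d - s \in (0, 2) .
\]
A \emph{container} is a bounded Borel set $\Lambda \subseteq \R^d$ whose volume $N = |\Lambda|$ is a positive integer. The Riesz gas (or jellium) in $\Lambda$ is the point process $X = \sum_{i = 1}^N \delta_{x_i}$, where $(x_1, \ldots, x_N) \in \Lambda^N$ has density proportional to
\[
 \exp \Biggl( -\beta \sum_{i < j} |x_i - x_j|^{-s} + \beta \sum_i \int_\Lambda |x_i - y|^{-s} dy \Biggr) .
\]
We denote its law by $\pr_\Lambda$. We write $\Lambda \to \R^d$ for a sequence of containers which eventually contain any given ball. An \emph{infinite Riesz gas} is a weak limit $\pr$ of $\pr_\Lambda$ along such a sequence. By Theorem~\ref{thm:local} below, every sequence has a convergent subsequence. Neither uniqueness nor translation invariance of the limit is assumed.

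Let $\Omega$ be a bounded, open, convex set containing the origin, and let
\[
 \Delta_R = X(R \Omega) - R^d |\Omega|
\]
be the excess charge of $R \Omega$. We call a function $\sigma$ on $\R^d$ \emph{admissible} if it is bounded and integrable, $\sigma \ge -1$ and $\int \sigma = 0$; one should think of $1 + \sigma$ as a density of particles. For $t \ge -|\Omega|$ we define
\begin{equation}\label{eq:J}
 J(t) = \inf \biggl\{ \frac{1}{2} \iint \frac{\sigma(x) \sigma(y)}{|x - y|^s} \, dx dy : \text{$\sigma$ is admissible, } \int_\Omega \sigma = t \biggr\} .
\end{equation}
In our main result, the event $\{\Delta_R / q \ge 1\}$ means $\{\Delta_R \ge q\}$ when $q > 0$, and $\{\Delta_R \le q\}$ when $q < 0$. For $q = -R^d |\Omega|$ it is the event that $R \Omega$ is empty.

\begin{thm}\label{thm:jlm}
Let $\pr$ be an infinite Riesz gas. Suppose that $q = q(R) \ge -R^d |\Omega|$ and that $|q| / a(R) \to \infty$ as $R \to \infty$, where
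\[
 a(R) = \begin{cases} R^{d - 1} & \text{if $s < d - 1$,} \\ R^{d - 1} \log R & \text{if $s = d - 1$,} \\ R^s & \text{if $s > d - 1$.} \end{cases}
\]
Then, as $R \to \infty$,
\begin{equation}\label{eq:jlm}
 \log \pr(\Delta_R / q \ge 1) = -(1 + o(1)) \, \beta R^{2 d - s} J(q / R^d) ,
\end{equation}
uniformly with respect to the choice of $\pr$.
\end{thm}

For a ball the constants can be evaluated. Let
\[
 \cds = \frac{2^\alpha \pi^{d/2} \Gamma(\alpha / 2)}{\Gamma(s / 2)} \, , \qquad \form(f) = \frac{1}{\cds} \, \|(-\Delta)^{\alpha/4} f\|_2^2 ,
\]
so that $(-\Delta)^{\alpha/2} |x|^{-s} = \cds \delta_0$.

\begin{thm}\label{thm:ball}
Let $\Omega = B$ be the unit ball. Then
\begin{equation}\label{eq:ball:large}
 J(-|B|) = \frac{\pi^d \, \Gamma(\frac{d}{2}) \Gamma(\frac{\alpha}{2})}{(d + \alpha) \Gamma(\frac{s}{2}) \Gamma(\frac{d + \alpha}{2})^2} \, , \qquad \lim_{t \to \infty} \frac{J(t)}{t^2} = \frac{\Gamma(\frac{\alpha}{2}) \Gamma(1 + \frac{s}{2})}{2 \Gamma(\frac{d}{2})} \, .
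\end{equation}
Furthermore, as $t \to 0$,
\begin{equation}\label{eq:ball:small}
 J(t) \sim \begin{cases}
 \dfrac{2^{\alpha - 1} \cds \Gamma(\frac{\alpha}{2})^2}{(1 + \alpha) \Gamma(\alpha)^2} \Bigl(1 - \dfrac{1}{\alpha}\Bigr)^{\!\alpha} \dfrac{|t|^{1 + \alpha}}{|\partial B|^\alpha} & \text{if $s < d - 1$,} \\[3ex]
 \dfrac{\pi \cds \, t^2}{2 |\partial B| \log(1 / |t|)} & \text{if $s = d - 1$,} \\[3ex]
 \dfrac{t^2}{2 \form(\ind_B)} & \text{if $s > d - 1$.}
 \end{cases}
\end{equation}
\end{thm}

\begin{remark}
\begin{enumerate}[label=(\alph*)]
\item The orders of magnitude in Theorem~\ref{thm:ball} are the same for every $\Omega$, see Lemma~\ref{lem:J}. Thus, if $s < d - 1$ and $q = R^b$, then the logarithm in~\eqref{eq:jlm} is of order $R^{(1 + \alpha) b - \alpha (d - 1)}$ for $d - 1 < b \le d$, and of order $R^{2 b - s}$ for $b \ge d$. Putting formally $\alpha = 2$ gives the exponents of~\cite{JLM}. When $s > d - 1$, the intermediate regime disappears.
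\item The closest earlier result in $d \ge 2$ is due to Peilen and Serfaty~\cite{PS}, who work in the bulk of a gas confined by a regular external potential. In our units, their discrepancy estimate says that $|\Delta_R| = O(R^{(2 d + s) / 3})$ outside an event of probability $O(e^{-c R^d})$. For a hole this is an upper bound with exponent $d$ instead of $2 d - s$. For $d = 1$, rigidity estimates and a central limit theorem for the periodic gas are proved in~\cite{Bo}. The large deviation principles of~\cite{CGZ,LS1} concern averages over the whole system, and they do not apply when $N \to \infty$ before $R \to \infty$.
\item We do not treat deviations with $|q| = O(a(R))$, the analogue of the Gaussian regime of~\cite{JLM}. For $s < d - 1$, formula~\eqref{eq:jlm} is not expected to hold there. For $s > d - 1$ the threshold $R^s$ is probably not optimal.
\end{enumerate}
\end{remark}

Theorem~\ref{thm:jlm} is derived from two finite-volume estimates, which require no regularity of the container. Let
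\[
 u(x) = \sum_i |x - x_i|^{-s} - \int_\Lambda |x - y|^{-s} dy
\]
be the potential generated by the gas. We fix a smooth radial probability density $\kappa$ supported in the unit ball, and we write $v = \kappa * u$.

\begin{thm}\label{thm:local}
There are constants $\theta = \theta(d, s) > 0$ and $C = C(d, s, \beta)$ such that in every container $\Lambda$ the one-point density of $\pr_\Lambda$ is at most $C$, and for all $x \in \R^d$,
\[
 \ex_\Lambda e^{-\beta u(x)} \le C , \qquad \ex_\Lambda e^{\beta \theta v(x)} \le C .
\]
\end{thm}

Let $D(\sigma)$ denote the double integral in~\eqref{eq:J}, and let $\|\sigma\|_* = \int \|\sigma\|_{L^\infty(B(x, 1))} dx$.

\begin{thm}\label{thm:laplace}
Let $\Lambda$ be a container, and let $\sigma$ be an admissible function which vanishes outside $\Lambda$. Then
\[
 \biggl| \log \ex_\Lambda \exp \biggl( \beta \int u \sigma \biggr) - \frac{\beta}{2} \, D(\sigma) \biggr| \le C(d, s, \beta) \, (1 + \|\sigma\|_\infty) \|\sigma\|_* .
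\]
\end{thm}

\begin{remark}
\begin{enumerate}[label=(\alph*)]
\item The bound on $\ex_\Lambda e^{-\beta u(x)}$ starts from a mean value inequality and Jensen's inequality. For Coulomb gases this is the isotropic averaging method of Thoma~\cite{Th1,Th2}, who used it to bound the one-point density; it goes back to an argument of Lebl\'e and, for ground states, of Lieb (see~\cite{RNS}). In the non-local case the averaging measure has heavy tails, and we confine it to the container by stopping a stable process at a random time. Randomised stopping is a known way to obtain bounded mean value kernels, and hence supremum estimates, for non-local operators, see~\cite{GK}.
\item The bound on $\ex_\Lambda e^{\beta \theta v(x)}$ is the step that makes our estimates two-sided. It is proved by the maximum principle: particles avoid the places where the potential is large, and where there are no particles, the background makes the potential strictly subharmonic. No induction on scales is needed.
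\item Expressing a Laplace transform as a ratio of partition functions with different backgrounds, as we do for Theorem~\ref{thm:laplace}, is standard, see~\cite{LS2}.
\end{enumerate}
\end{remark}

The article is organised as follows. Section~\ref{sec:pre} fixes the notation and collects elementary facts. In Section~\ref{sec:general} we prove Theorems~\ref{thm:local} and~\ref{thm:laplace}; the main work is done in Lemmas~\ref{lem:lower} and~\ref{lem:upper}. Theorems~\ref{thm:jlm} and~\ref{thm:ball} are proved in Section~\ref{sec:jlm}, and two special cases are written out in Section~\ref{sec:ex}. Appendix~\ref{sec:obstacle} contains the facts about the obstacle problem that we need.

\section{Preliminary results}\label{sec:pre}

By $C$ and $c$ we denote positive constants which depend only on $d$, $s$, $\beta$ and, where this set is involved, $\Omega$. Further dependence is shown by subscripts. We write $\langle f, m \rangle = \int f dm$ and $f_\pm = \max(\pm f, 0)$.

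\subsection{Riesz potentials}

The facts in this subsection are classical, see~\cite{FOT,La}. Let $U f = |x|^{-s} * f$, $D(f, h) = \int h \, U f$ and $D(f) = D(f, f)$. For $f \in C_b^2(\R^d)$ let
\begin{equation}\label{eq:L}
 L f(x) = -\frac{1}{\cds} (-\Delta)^{\alpha/2} f(x) = \frac{c_L}{2} \int \frac{f(x + z) + f(x - z) - 2 f(x)}{|z|^{d + \alpha}} \, dz ,
\end{equation}
with the appropriate constant $c_L > 0$. This is the generator of a transient isotropic $\alpha$-stable process $Y_t$, whose potential operator is $U$. We write $\mathbf{E}^y$ for the expectation when $Y_0 = y$. If $\ph \in C_c^\infty$, then $L \ph$ is bounded and integrable, it vanishes at infinity, $\int L \ph = 0$, and $U L \ph = L U \ph = -\ph$.

The completion $\hil$ of $C_c^\infty$ with respect to $\form$ is embedded in $L^{2 d / s}$, and $\form(\ph_+) \le \form(\ph)$ for $\ph \in \hil$. If $f$ is bounded and integrable, then $U f$ is a bounded continuous element of $\hil$, and $\form(U f, \ph) = \int f \ph$ for $\ph \in \hil$. Hence $\form(U f) = D(f)$, and
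\begin{equation}\label{eq:dual}
 \biggl( \int f \ph \biggr)^{\!2} \le D(f) \form(\ph) , \qquad \frac{D(f)}{2} \ge \int f \ph - \frac{\form(\ph)}{2} \, .
\end{equation}
Convolution with a probability density increases neither $D$ nor $\form$. We also have $D(f(\cdot / R)) = R^{d + \alpha} D(f)$; note that $d + \alpha = 2 d - s$.

Let $T(x)$ be the mean exit time of $Y_t$ from $\Omega$. It is a bounded element of $\hil$ which vanishes outside $\Omega$, and
\begin{equation}\label{eq:T}
 \form(T) = \int T , \qquad L T = -\ind_\Omega + \nu
\end{equation}
in the sense of distributions, where $\nu \ge 0$ is the balayage of $\ind_\Omega$ onto $\R^d \setminus \Omega$.

\subsection{Gases with a general background}

We need to vary both the background and the reference measure. Let $M \ge 1$. By an \emph{$M$-pair} we mean Borel functions $b$, $\mu$ with bounded support such that
\[
 0 \le b \le 1 , \qquad 0 \le \mu \le M b , \qquad N = \int \mu \ \text{ is a positive integer.}
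\]
For a configuration $X = \sum_{i = 1}^n \delta_{x_i}$, where $n \ge 0$ need not be equal to $N$, we let
\[
 H_\mu(X) = \sum_{i < j} |x_i - x_j|^{-s} - \langle U \mu, X \rangle + \frac{D(\mu)}{2} \, , \qquad Z_n = \frac{1}{n!} \int e^{-\beta H_\mu(X)} \prod_{i = 1}^n b(x_i) dx_i .
\]
Let $\ex_n$ be the expectation with respect to the corresponding Gibbs measure, and write
\[
 Z(b, \mu) = Z_N , \qquad z_n = Z_{n - 1} / Z_n , \qquad u = U(X - \mu) , \qquad v = \kappa * u .
\]
The law $\pr_\Lambda$ corresponds to $b = \mu = \ind_\Lambda$ and $n = N$.

Since $H_\mu(X + \delta_y) = H_\mu(X) + u(y)$, for $f \ge 0$ we have Widom's insertion formula~(\cite{Wi}):
\begin{equation}\label{eq:insert}
 \ex_n \sum_{i = 1}^n f(x_i, X - \delta_{x_i}) = z_n \int \ex_{n - 1} \bigl( f(y, X) e^{-\beta u(y)} \bigr) b(y) dy .
\end{equation}
If $\mu' = \mu + \sigma$, then, by expanding $D(\mu')$,
\begin{equation}\label{eq:square}
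 H_\mu(X) - H_{\mu'}(X) = \langle U \sigma, X - \mu \rangle - \frac{D(\sigma)}{2} = \langle U \sigma, X - \mu' \rangle + \frac{D(\sigma)}{2} \, .
\end{equation}

Let $\omega$ be the probability density proportional to $(1 + |x|^2)^{-(d + \alpha)/2}$. It is known that $U \omega(x) = (1 + |x|^2)^{-s/2}$, see~\cite{Li}. The function $|x|^{-s} - U \omega(x)$ is non-negative, and it is integrable because $d - 2 < s < d$. Convolving it with $X - \mu$, we obtain the mean value inequality
\begin{equation}\label{eq:mean}
 u(x) \ge \omega * u(x) - C M ,
\end{equation}
valid for all configurations and all $x \in \R^d$.

\subsection{Smooth indicator functions}

For $r > 0$ define
\[
 \ell(r) = 1 + \int_{\min(r, 1)}^1 x^{-\alpha} dx .
\]
This function is non-increasing, $a(R)$ is comparable with $R^s \ell(1 / R)$ for large $R$, and
\begin{equation}\label{eq:ell}
 r^{1 - \alpha} \le C \ell(r) \quad \text{for $r \le 1$,} \qquad \ell(\eta r) \le C_\eta \ell(r) \quad \text{for $\eta, r > 0$.}
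\end{equation}
Fix $r_0 > 0$ such that $B(0, r_0) \subseteq \Omega$. For $0 < r \le 1/4$ let $\kappa_r$ be the density $\kappa$ rescaled to $B(0, r_0 r)$, and let $\chi_r = \kappa_r * \ind_\Omega$. By convexity, $\ind_{(1 - r) \Omega} \le \chi_r \le \ind_{(1 + r) \Omega}$. The second difference of $\chi_r$ with step $z$ is bounded by $C \min(|z|^2 / r^2, 1)$, and its $L^1$ norm is at most $C \min(|z|^2 / r, |z|, 1)$. Thus, by~\eqref{eq:L} and~\eqref{eq:ell},
\begin{equation}\label{eq:chi}
 \|\nabla \chi_r\|_\infty \le \frac{C}{r} \, , \qquad \|L \chi_r\|_\infty \le \frac{C}{r^\alpha} \, , \qquad \form(\chi_r) \le \|L \chi_r\|_1 \le C \ell(r) .
\end{equation}

Suppose that $\ind_{(1 - 2 r) \Omega} \le \chi \le \ind_{(1 + 2 r) \Omega}$, and that $\nu$ is the difference of a non-negative locally finite measure and the Lebesgue measure. Then
\[
 \nu((1 - 2 r) \Omega) - C r \le \langle \chi, \nu \rangle \le \nu((1 + 2 r) \Omega) + C r .
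\]
In order to treat both signs of the charge at once, we use this in the following form: if $t \ne 0$, $r \le \eta |t|$ and $\rho_\pm = 1 \pm 2 r \operatorname{sign} t$, then
\begin{equation}\label{eq:sandwich}
 \frac{\nu(\rho_- \Omega)}{t} - C \eta \le \frac{\langle \chi, \nu \rangle}{t} \le \frac{\nu(\rho_+ \Omega)}{t} + C \eta .
\end{equation}

\section{General estimates}\label{sec:general}

\subsection{Lower tail of the potential}

\begin{lem}\label{lem:lower}
For every $M$-pair, $1 \le n \le N + 1$ and $x \in \R^d$,
\begin{equation}\label{eq:lower}
 z_n \ex_{n - 1} e^{-\beta u(x)} \le e^{C M} .
\end{equation}
In particular, $z_n \le e^{C M}$.
\end{lem}

\begin{proof}
\emph{Step 1.} We construct a function $A$ and a number $p \ge 0$ such that
\begin{equation}\label{eq:cloud}
 0 \le A \le C M , \qquad \int A b = 1 , \qquad A + U(A b) = U \omega(\cdot - x) + p .
\end{equation}
Let $I_t = \int_0^t b(Y_r) dr$. Since $U b$ is bounded, $I_\infty$ is almost surely finite. Define
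\[
 G(y) = \mathbf{E}^y \int_0^\infty e^{-I_t} \omega(Y_t - x) dt , \qquad h(y) = \mathbf{E}^y e^{-I_\infty} .
\]
By the Markov property and the identity $\int_0^t b(Y_r) e^{-(I_t - I_r)} dr = 1 - e^{-I_t}$,
\[
 G + U(G b) = U \omega(\cdot - x) , \qquad h + U(h b) = 1 .
\]
In particular, $0 \le G \le 1$ and $U(G b)(y) \le U \omega(y - x)$. Multiplying the last inequality by $|y|^s$ and letting $|y| \to \infty$, we find that $m_1 = \int G b \le 1$.

Let $m_2 = \int h b$. Since $0 \le h b \le 1$, rearrangement gives $U(h b) \le C m_2^{\alpha / d}$. If the right-hand side is at most $1/2$, then $h \ge 1/2$ everywhere, and so $m_2 \ge \frac{1}{2} \int b \ge 1 / (2 M)$. Otherwise $m_2 \ge c$. In either case $1 / m_2 \le C M$, and~\eqref{eq:cloud} holds with $p = (1 - m_1) / m_2$ and $A = G + p h$.

\emph{Step 2.} Let $X$ consist of $n - 1$ points. We integrate the identity in~\eqref{eq:cloud} with respect to $X - \mu$, which has total mass $n - 1 - N \le 0$. This gives
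\[
 \langle A, X \rangle - \int A \mu + \int u A b \le \omega * u(x) .
\]
Since $\int A \mu \le M$, it follows from~\eqref{eq:mean} that $u(x) \ge \langle A, X \rangle + \int u A b - C M$. By Jensen's inequality for the probability density $A b$,
\[
 e^{-\beta u(x)} \le e^{C M} \int A(y) e^{-\beta \langle A, X \rangle} e^{-\beta u(y)} b(y) dy .
\]

\emph{Step 3.} We take expectations and use~\eqref{eq:insert}. With $S = \sum_{i = 1}^n A(x_i)$, we obtain
\[
 z_n \ex_{n - 1} e^{-\beta u(x)} \le e^{C M} \, \ex_n \sum_{i = 1}^n A(x_i) e^{-\beta (S - A(x_i))} \le e^{C M + \beta \|A\|_\infty} \, \ex_n (S e^{-\beta S}) .
\]
As $S e^{-\beta S} \le 1 / \beta$, this proves~\eqref{eq:lower}. Finally, $u(x) \to 0$ as $|x| \to \infty$, uniformly with respect to configurations in the support of $b$. Hence $z_n \le e^{C M}$.
\end{proof}

\subsection{Upper tail of the potential}

\begin{lem}\label{lem:upper}
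There is $\theta = \theta(d, s) > 0$ with the following property. If an $M$-pair satisfies $\mu \ge \eps b$ for some $\eps \in (0, 1]$, and $K = M + \log(1 / \eps)$, then for all $x \in \R^d$,
\begin{equation}\label{eq:upper}
 \ex_N e^{\beta \theta v(x)} \le e^{C K} , \qquad \ex_N e^{-\beta u(x)} \le e^{C K} ,
\end{equation}
and
\begin{equation}\label{eq:first}
 \ex_N |v(x)| \le \ex_N (\kappa * |u|)(x) \le C K .
\end{equation}
\end{lem}

\begin{proof}
Choose $\theta \in (0, 1/2]$ so that $\theta \kappa(\cdot - x) \le \omega(\cdot - y)$ whenever $|x - y| \le 1$. Let $n \in \{N, N + 1\}$.

\emph{Step 1.} Suppose that $|x - y| \le 1$. Then $\omega(\cdot - y) = \theta \kappa(\cdot - x) + (1 - \theta) \tilde{\omega}$ for a probability density $\tilde{\omega}$. Thus, by~\eqref{eq:mean} applied at $y$,
\[
 \theta v(x) - u(y) \le C M - (1 - \theta) \int u \tilde{\omega} .
\]
Using Jensen's inequality twice, and then Lemma~\ref{lem:lower}, we get
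\begin{equation}\label{eq:near}
 \ex_{n - 1} e^{\beta \theta v(x) - \beta u(y)} \le e^{C M} \biggl( \int \ex_{n - 1} e^{-\beta u(y')} \, \tilde{\omega}(y') dy' \biggr)^{\! 1 - \theta} \le e^{C M} z_n^{\theta - 1} .
\end{equation}

\emph{Step 2.} Let $w_n(x) = \ex_n e^{\beta \theta v(x)}$. The function $v = (U \kappa) * (X - \mu)$ and each of its derivatives are bounded uniformly with respect to the configuration. Therefore $w_n \in C_b^2$, and $L$ can be applied under the expectation. Also, $w_n(x) \to 1$ as $|x| \to \infty$.

We have $L v = \kappa * \mu - \kappa * X$. By~\eqref{eq:L} and convexity of the exponential function, $L e^{\beta \theta v} \ge \beta \theta e^{\beta \theta v} L v$ (an inequality of C\'ordoba--C\'ordoba type, see~\cite{CC}). Hence
\[
 L w_n(x) \ge \beta \theta \Bigl( (\kappa * \mu)(x) \, w_n(x) - \ex_n \bigl( e^{\beta \theta v(x)} (\kappa * X)(x) \bigr) \Bigr) .
\]
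Adding a particle at $y$ increases $v(x)$ by $U \kappa(x - y) \le C$. Thus, by~\eqref{eq:insert} and~\eqref{eq:near},
\[
 \ex_n \bigl( e^{\beta \theta v(x)} (\kappa * X)(x) \bigr) \le C z_n \int \kappa(x - y) \, \ex_{n - 1} e^{\beta \theta v(x) - \beta u(y)} \, b(y) dy \le e^{C M} z_n^\theta \, (\kappa * b)(x) .
\]
Since $\mu \ge \eps b$, we conclude that
\begin{equation}\label{eq:sub}
 L w_n \ge \beta \theta \, (\kappa * b) \bigl( \eps w_n - e^{C M} z_n^\theta \bigr) .
\end{equation}

\emph{Step 3.} Suppose that $\sup w_n > 1$. Then $w_n$ is not constant, and it attains its maximum at some point $x_0$. By~\eqref{eq:L}, $L w_n(x_0) < 0$, so the last factor in~\eqref{eq:sub} is negative at $x_0$. In other words,
\begin{equation}\label{eq:max}
 \sup w_n > 1 \qquad \text{implies} \qquad \sup w_n \le \eps^{-1} e^{C M} z_n^\theta .
\end{equation}
For $n = N$, this and the bound $z_N \le e^{C M}$ give the first inequality in~\eqref{eq:upper}.

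For $n = N + 1$ the total charge is $1$, so $|x|^s v(x) \to 1$ as $|x| \to \infty$, uniformly with respect to the configuration. Therefore $\sup w_{N + 1} > 1$, and~\eqref{eq:max} shows that $z_{N + 1}^\theta \ge \eps e^{-C M}$. The second inequality in~\eqref{eq:upper} now follows from~\eqref{eq:lower} with $n = N + 1$.

Finally, by~\eqref{eq:upper}, the bound $e^{\beta u_-} \le 1 + e^{-\beta u}$ and Jensen's inequality, both $\ex_N v(x)$ and $\ex_N u_-(x)$ are at most $C K$. Since $\kappa * |u| = v + 2 \kappa * u_-$, we obtain~\eqref{eq:first}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By~\eqref{eq:insert}, the one-point density is $z_N b(x) \ex_{N - 1} e^{-\beta u(x)}$. It suffices to apply Lemmas~\ref{lem:lower} and~\ref{lem:upper} with $b = \mu = \ind_\Lambda$ and $M = \eps = 1$.
\end{proof}

It follows that the laws $\pr_\Lambda$ are tight, and that the intensity of an infinite Riesz gas is bounded. In particular, almost surely no particle lies on $\partial (R \Omega)$. Hence the $\pr$-probability of any event determined by $\Delta_R$ is the limit of its $\pr_\Lambda$-probabilities along the sequence that defines $\pr$.

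\subsection{Free energy}

\begin{proof}[Proof of Theorem~\ref{thm:laplace}]
Let $M = 1 + \|\sigma\|_\infty$, $\mu_t = \ind_\Lambda + t \sigma$ and $f(t) = \log Z(\ind_\Lambda, \mu_t)$ for $t \in [0, 1]$. By~\eqref{eq:square},
\[
 f(t) - f(0) = \log \ex_\Lambda \exp \biggl( \beta t \int u \sigma \biggr) - \frac{\beta t^2}{2} \, D(\sigma) .
\]
The variable $\int u \sigma = \langle U \sigma, X - \ind_\Lambda \rangle$ is bounded, so $f$ is smooth. Its derivative $f'(t)$ is the expectation of $\beta \int \sigma \, U(X - \mu_t)$ for the $N$-particle gas associated with the $M$-pair $(\ind_\Lambda, \mu_t)$. Lemma~\ref{lem:upper} applies to this pair with $\eps = 1 - t$. For any $g \ge 0$,
\[
 \int |\sigma| g = \iint \kappa(x - y) |\sigma(y)| g(y) \, dy dx \le \|\sigma\|_* \|\kappa * g\|_\infty .
\]
Thus, \eqref{eq:first} gives $|f'(t)| \le C (M - \log(1 - t)) \|\sigma\|_*$, and by integration,
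\begin{equation}\label{eq:lip}
 \bigl| \log Z(\ind_\Lambda, \ind_\Lambda + \sigma) - \log Z(\ind_\Lambda, \ind_\Lambda) \bigr| \le C M \|\sigma\|_* .
\end{equation}
This is equivalent to the assertion of the theorem.
\end{proof}

\subsection{The cost of a prescribed density}

For $\chi \in C_c^\infty$ we define the fluctuation
\[
 F(\chi) = \langle \kappa * \chi, X \rangle - \int \chi .
\]

\begin{prop}\label{prop:cost}
Let $\sigma$ be admissible, and let $M = 2 + \|\sigma\|_\infty$. The following statements hold along every sequence $\Lambda \to \R^d$.
\begin{enumerate}[label={\rm(\alph*)}]
\item We have
\[
 \limsup \pr_\Lambda \biggl( \int v \sigma \ge D(\sigma) \biggr) \le \exp \Bigl( -\tfrac{\beta}{2} D(\sigma) + C M \|\sigma\|_1 \Bigr) .
\]
\item Suppose that $\sigma \ge \eps - 1$, where $0 < \eps < 1$, and let $K = M + \log(1 / \eps)$. For $\chi \in C_c^\infty$, let $E$ be the event
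\[
 \biggl| F(\chi) - \int \chi \sigma \biggr| \le C K \|L \chi\|_1 + 2 \|\nabla \chi\|_\infty \|\sigma\|_1 .
\]
Then $\liminf \pr_\Lambda(E) \ge \frac{1}{2} \exp \bigl( -\frac{\beta}{2} D(\sigma) - C K \|\sigma\|_1 \bigr)$.
\item If $\kappa * \sigma = -1$ on a bounded Borel set $V$, then
\[
 \liminf \pr_\Lambda(X(V) = 0) \ge \exp \Bigl( -\tfrac{\beta}{2} D(\sigma) - e^{C M} \|\sigma\|_1 \Bigr) .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma_k$ be equal to $\sigma$ in $B(0, k)$, to zero outside $B(0, 2 k)$, and to a constant in the remaining annulus, chosen so that $\int \sigma_k = 0$. This constant tends to zero as $k \to \infty$. Hence for large $k$ the function $\sigma_k$ is admissible, $1 + \|\sigma_k\|_\infty \le M$, and $\sigma_k$ satisfies the assumption of~(b) or~(c) whenever $\sigma$ does. Furthermore,
\[
 \|\sigma_k\|_1 \le \|\sigma\|_1 , \qquad \|\sigma_k - \sigma\|_1 \to 0 , \qquad D(\kappa * \sigma_k) \le D(\sigma_k) \to D(\sigma) ,
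\]
and $\|\kappa * \sigma_k\|_* \le C \|\sigma\|_1$. In each part we fix a large $k$, consider $\Lambda \supseteq B(0, 2 k + 1)$, and let first $\Lambda \to \R^d$ and then $k \to \infty$.

(a) Let $\zeta > 0$. By~\eqref{eq:first}, the probability that $|\int v (\sigma - \sigma_k)| > \zeta$ does not exceed $C \|\sigma - \sigma_k\|_1 / \zeta$. Since $\int v \sigma_k = \int u \, (\kappa * \sigma_k)$, Theorem~\ref{thm:laplace} and Markov's inequality give
\[
 \pr_\Lambda \biggl( \int v \sigma_k \ge D(\sigma) - \zeta \biggr) \le \exp \Bigl( -\beta D(\sigma) + \beta \zeta + \tfrac{\beta}{2} D(\sigma_k) + C M \|\sigma\|_1 \Bigr) .
\]
We pass to the two limits, and then let $\zeta \to 0$.

(b) Let $\mu' = \ind_\Lambda + \kappa * \sigma_k$, and let $\pr'$, $\ex'$ and $v'$ refer to the $N$-particle gas associated with the $M$-pair $(\ind_\Lambda, \mu')$. By~\eqref{eq:square},
\begin{equation}\label{eq:tilt}
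 \pr_\Lambda(E) = \frac{Z(\ind_\Lambda, \mu')}{Z(\ind_\Lambda, \ind_\Lambda)} \, e^{-\beta D(\kappa * \sigma_k) / 2} \, \ex' \biggl( \ind_E \exp \biggl( -\beta \int v' \sigma_k \biggr) \biggr) .
\end{equation}
We have $\mu' \ge \eps \ind_\Lambda$. By~\eqref{eq:first} and Markov's inequality, with $\pr'$-probability at least $1/2$,
\[
 \biggl| \int v' \sigma_k \biggr| \le C K \|\sigma\|_1 \qquad \text{and} \qquad \biggl| \int v' L \chi \biggr| \le C K \|L \chi\|_1 .
\]
For large $k$,
\[
 -\int v' L \chi = \langle \kappa * \chi, X - \mu' \rangle = F(\chi) - \int (\kappa * \kappa * \chi) \sigma ,
\]
and $|\kappa * \kappa * \chi - \chi| \le 2 \|\nabla \chi\|_\infty$. Thus, the second of the two inequalities implies $E$. It remains to use the first one, together with~\eqref{eq:lip}, in~\eqref{eq:tilt}.

(c) With the same $\mu'$, let $b' = \min(1, \mu')$. Then $b' \le \mu' \le M b'$, $b' \le \ind_\Lambda$, and $b' = 0$ on $V$. Let now $\ex'$ refer to the pair $(b', \mu')$. By~\eqref{eq:square},
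\[
 \pr_\Lambda(X(V) = 0) \ge \ex_\Lambda \prod_i b'(x_i) = \frac{Z(b', \mu')}{Z(\ind_\Lambda, \ind_\Lambda)} \, e^{-\beta D(\kappa * \sigma_k) / 2} \, \ex' \exp \biggl( -\beta \int v' \sigma_k \biggr) .
\]
By Jensen's inequality and~\eqref{eq:first} with $\eps = 1$, the last expectation is at least $e^{-C M \|\sigma\|_1}$. Let $b_t = b' + t (\ind_\Lambda - b')$ for $t \in [0, 1]$. Lemma~\ref{lem:lower}, applied to the $M$-pair $(b_t, \mu')$, gives
\[
 \frac{d}{dt} \log Z(b_t, \mu') = z_N \int \ex_{N - 1} e^{-\beta u(y)} \, (\ind_\Lambda - b')(y) dy \le e^{C M} \int (\kappa * \sigma_k)_- \le e^{C M} \|\sigma\|_1 .
\]
Hence $Z(b', \mu') \ge Z(\ind_\Lambda, \mu') \exp(-e^{C M} \|\sigma\|_1)$, and we conclude by~\eqref{eq:lip}.
\end{proof}

\section{Large charge fluctuations}\label{sec:jlm}

\subsection{The rate function}

The function $J$ is convex and non-negative, and $J(0) = 0$. Hence it is monotone on either side of $0$.

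\begin{lem}\label{lem:J}
For $t \ge -|\Omega|$, $t \ne 0$,
\begin{equation}\label{eq:J:est}
 \frac{c \, t^2}{\ell(|t|)} \le J(t) \le \frac{C t^2}{\ell(|t|)} \, .
\end{equation}
Furthermore, $J$ is continuous at $-|\Omega|$, and $J(-|\Omega|) = \frac{1}{2} \int T$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $r = \eta \min(|t|, 1)$ with $\eta$ small, and let $f(x) = \chi_r((1 - r \operatorname{sign} t) x)$. Then $t (f - \ind_\Omega) \ge 0$ and $\|f - \ind_\Omega\|_1 \le C \eta |t|$. If $\sigma$ is admissible and $\int_\Omega \sigma = t$, then $\sigma \ge -1$ implies that $t^{-1} \int f \sigma \ge 1 - C \eta$. By~\eqref{eq:dual},
\begin{equation}\label{eq:J:low}
 J(t) \ge \frac{(1 - C \eta)^2 t^2}{2 \form(f)} \, .
\end{equation}
With $\eta$ fixed, \eqref{eq:chi} and~\eqref{eq:ell} give the lower bound in~\eqref{eq:J:est}.

\emph{Step 2.} Let $S$ be a ball disjoint from $\Omega$, with $|S| \ge \max(|t|, 1)$. The admissible function $t (\ind_\Omega / |\Omega| - \ind_S / |S|)$ shows that $J(t) \le C t^2$. This is sufficient unless $|t|$ is small.

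For small $|t|$, let $0 < r \le 1/4$ and $f(x) = \chi_r((1 - r) x)$, so that $\ind_\Omega \le f \le \ind_{(1 + 3 r) \Omega}$. If $x \in \partial (\rho \Omega)$ with $0 < \rho < 1$, then, by convexity, $f$ vanishes on a half-space within distance $C (1 + 3 r - \rho)$ of $x$. Hence $-L f(x) \ge c (1 + 3 r - \rho)^{-\alpha}$, and so
\[
 m_r = -\int_\Omega L f \ge c \, \ell(r) .
\]
Let $\sigma = -(t / m_r) L f$. By~\eqref{eq:chi} and~\eqref{eq:ell}, $\|\sigma\|_\infty \le C_1 |t| / r$ for a constant $C_1$. Thus, $\sigma$ is admissible when $r = C_1 |t|$, and with this choice,
\begin{equation}\label{eq:J:up}
 J(t) \le \frac{t^2 \form(f)}{2 m_r^2} \le \frac{C t^2}{\ell(|t|)} \, .
\end{equation}

\emph{Step 3.} If $\sigma$ is admissible and $\int_\Omega \sigma = t$, then, by~\eqref{eq:dual} with $\ph = -T$ and by~\eqref{eq:T},
\[
 \frac{D(\sigma)}{2} \ge \frac{1}{2} \int T - \int T (1 + \sigma) \ge \frac{1}{2} \int T - \|T\|_\infty (t + |\Omega|) .
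\]
Conversely, let $T_r = (1 + 2 r)^\alpha \kappa_r * T(\cdot / (1 + 2 r)) \in C_c^\infty$. By~\eqref{eq:T}, $L T_r$ is admissible, and
\begin{equation}\label{eq:hole}
 L T_r = -1 \ \text{ on } (1 + r) \Omega , \qquad D(L T_r) = \form(T_r) \le (1 + 2 r)^{d + \alpha} \int T .
\end{equation}
Hence $J(-|\Omega|) \le \frac{1}{2} \int T$. Since $J$ is monotone on $[-|\Omega|, 0]$, both remaining statements follow.
\end{proof}

\subsection{Nearly optimal densities}

To apply Proposition~\ref{prop:cost}, we need near-minimisers in~\eqref{eq:J} whose norms are controlled uniformly in $t$.

\begin{lem}\label{lem:profile}
Let $0 < \gamma < 1/2$, and let $\eta > 0$ be small enough, depending on $\gamma$. Suppose that $t \ge -(1 - \gamma) |\Omega|$, $t \ne 0$, $r = \eta \min(|t|, 1)$, and $\tau$ is one of the numbers $(1 \pm \sqrt{\eta}) t$. Then there are an admissible function $\sigma$ and a number $\lambda$ with $\lambda t > 0$, such that $\psi = U \sigma - \lambda \chi_r$ is non-negative and integrable, and
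\begin{gather}
 \int \chi_r \sigma = \tau , \qquad D(\sigma) = \lambda \tau - \int \psi , \qquad \biggl| \frac{D(\sigma)}{2} - J(t) \biggr| \le C_\gamma \sqrt{\eta} \, J(t) , \label{eq:profile:1} \\
 \|\sigma\|_1 \le C_{\gamma, \eta} |t| , \qquad \|\sigma\|_\infty \le C_{\gamma, \eta} \max(|t|, 1) . \label{eq:profile:2}
\end{gather}
\end{lem}

\begin{proof}
We have $(1 + \gamma) t \ge -|\Omega|$, and $J((1 + \gamma) t) \le C J(t)$ by~\eqref{eq:J:est}. Therefore, by convexity,
\begin{equation}\label{eq:J:lip}
 |J(\xi t) - J(t)| \le C_\gamma |\xi - 1| J(t) \qquad \text{for $0 \le \xi \le 1 + \gamma / 2$.}
\end{equation}
Let $\rho_\pm$ be as in~\eqref{eq:sandwich}, and let $\xi \in [1, 1 + \gamma]$. Take a near-minimiser for $J(\xi t)$, and dilate it by the factor $\rho_-$. By~\eqref{eq:sandwich}, this gives an admissible function $\sigma^*$ with
\[
 \frac{1}{t} \int \chi_r \sigma^* \ge \xi - C \eta , \qquad \frac{D(\sigma^*)}{2} \le (1 + C \eta) J(\xi t) .
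\]
For $\lambda t \ge 0$ let $\sigma_\lambda$ be the function given by Lemma~\ref{lem:obstacle} for $\ph = \lambda \chi_r$. Then $\tau_\lambda = \int \chi_r \sigma_\lambda$ is continuous in $\lambda$, and $\tau_0 = 0$. Comparing $\sigma_\lambda$ with $\sigma^*$ by means of Lemma~\ref{lem:obstacle}(c), we find that
\begin{equation}\label{eq:compare}
 \frac{D(\sigma_\lambda)}{2} + \lambda t \Bigl( \xi - C \eta - \frac{\tau_\lambda}{t} \Bigr) \le (1 + C \eta) J(\xi t) .
\end{equation}
Take $\xi = 1 + \gamma$. If $\lambda t = C_\gamma J(t)$ with $C_\gamma$ large enough, then~\eqref{eq:compare} forces $\tau_\lambda / t \ge 1 + \gamma / 2$. Hence we can choose $\lambda$ so that
\[
 \tau_\lambda = \tau , \qquad 0 < \lambda t \le C_\gamma J(t) ,
\]
and we let $\sigma = \sigma_\lambda$. The properties of $\psi$ and the two equalities in~\eqref{eq:profile:1} follow from Lemma~\ref{lem:obstacle}(b).

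For $\xi = 1 + 2 \sqrt{\eta}$ the second term in~\eqref{eq:compare} is non-negative, so $D(\sigma) / 2 \le (1 + C \eta) J(\xi t)$. On the other hand, by~\eqref{eq:sandwich}, the number $t' = \int_\Omega \sigma(\rho_+ x) dx$ satisfies $t' / t \ge 1 - 2 \sqrt{\eta}$, and therefore
\[
 D(\sigma) / 2 \ge \rho_+^{d + \alpha} J(t') \ge (1 - C \eta) J((1 - 2 \sqrt{\eta}) t) .
\]
In view of~\eqref{eq:J:lip}, this completes the proof of~\eqref{eq:profile:1}.

Finally, $|\lambda| \le C_\gamma |t| / \ell(|t|)$ by~\eqref{eq:J:est}. By Lemma~\ref{lem:obstacle}(a) and~\eqref{eq:chi}, we have $\|\sigma\|_1 \le C |\lambda| \ell(r)$ and $-1 \le \sigma \le C |\lambda| r^{-\alpha}$. Together with~\eqref{eq:ell}, these bounds give~\eqref{eq:profile:2}.
\end{proof}

\subsection{Proof of the main result}

Throughout this subsection we write
\[
 t = \frac{q}{R^d} \, , \qquad m = \min(|t|, 1) , \qquad I = R^{d + \alpha} J(t) , \qquad \eps_R = \frac{\ell(m)}{m R^\alpha} \, .
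\]
The assumption on $q$ says that $|t| R^\alpha / \ell(1 / R) \to \infty$. As $R^\alpha / \ell(1 / R) \to \infty$, the same is true with $|t|$ replaced by $m$. By~\eqref{eq:ell}, it follows that $m R \to \infty$. Hence $\ell(m) \le \ell(1 / R)$ for large $R$, and $\eps_R \to 0$. By~\eqref{eq:J:est}, $\eps_R I$ is comparable with $|q| |t| / m \ge |q|$, and in particular $I \to \infty$.

We fix $\gamma \in (0, 1/2)$, and first we consider those $R$ for which
\begin{equation}\label{eq:gamma}
 t \ge -(1 - \gamma) |\Omega| .
\end{equation}
Let $\eta$, $r$, $\tau$, $\lambda$, $\sigma$ and $\psi$ be as in Lemma~\ref{lem:profile}. For $R' = R / \rho_\pm$, define $\sigma' = \sigma(\cdot / R')$, $\chi' = \chi_r(\cdot / R')$ and $M = 2 + \|\sigma\|_\infty \le C_{\gamma, \eta} |t| / m$. By~\eqref{eq:profile:1},
\begin{equation}\label{eq:energy}
 |D(\sigma') / 2 - I| \le C_\gamma \sqrt{\eta} \, I ,
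\end{equation}
and by~\eqref{eq:profile:2} and~\eqref{eq:chi},
\begin{equation}\label{eq:errors}
 M \|\sigma'\|_1 \le C_{\gamma, \eta} \eps_R I , \quad M \|L \chi'\|_1 \le C_{\gamma, \eta} \eps_R |q| , \quad \|\nabla \chi'\|_\infty \|\sigma'\|_1 \le C_{\gamma, \eta} \frac{|q|}{m R} \, .
\end{equation}
Since $r R' \to \infty$, for large $R$ the function $(\kappa * \chi')(R' x)$ lies between the indicator functions of $(1 - 2 r) \Omega$ and $(1 + 2 r) \Omega$. Thus, \eqref{eq:sandwich} applied to the rescaled configuration reads
\begin{equation}\label{eq:sandwich:X}
 \frac{\Delta_{\rho_- R'}}{t R'^d} - C \eta \le \frac{F(\chi')}{t R'^d} \le \frac{\Delta_{\rho_+ R'}}{t R'^d} + C \eta .
\end{equation}

\begin{proof}[Proof of the upper bound of Theorem~\ref{thm:jlm} under~\eqref{eq:gamma}]
Take $\tau = (1 - \sqrt{\eta}) t$ and $R' = R / \rho_-$. If $\Delta_R / q \ge 1$, then~\eqref{eq:sandwich:X} gives
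\[
 \frac{F(\chi')}{t R'^d} \ge \rho_-^d - C \eta \ge 1 - \sqrt{\eta} ,
\]
and so $\lambda F(\chi') \ge \lambda \tau R'^d$. We have $U \sigma' = R'^\alpha (\lambda \chi' + \psi(\cdot / R'))$, where $\psi \ge 0$. Hence, if $\Lambda$ contains the support of $\kappa * \chi'$,
\[
 \int v \sigma' = \langle \kappa * U \sigma', X - \ind_\Lambda \rangle \ge R'^\alpha \biggl( \lambda F(\chi') - R'^d \int \psi \biggr) \ge R'^{d + \alpha} \biggl( \lambda \tau - \int \psi \biggr) = D(\sigma') .
\]
By Proposition~\ref{prop:cost}(a), \eqref{eq:energy} and~\eqref{eq:errors},
\[
 \log \pr(\Delta_R / q \ge 1) \le -\beta I \bigl( 1 - C_\gamma \sqrt{\eta} - C_{\gamma, \eta} \eps_R \bigr) .
\]
We let $R \to \infty$, and then $\eta \to 0$.
\end{proof}

\begin{proof}[Proof of the lower bound of Theorem~\ref{thm:jlm} under~\eqref{eq:gamma}]
Take $\tau = (1 + \sqrt{\eta}) t$ and $R' = R / \rho_+$. We apply Proposition~\ref{prop:cost}(b) to $(1 - \eta) \sigma'$ and $\chi'$, with $\eps = \eta$. By~\eqref{eq:errors}, on the event $E$ we have
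\[
 \frac{F(\chi')}{t R'^d} \ge (1 - \eta) (1 + \sqrt{\eta}) - C_{\gamma, \eta} \Bigl( \eps_R + \frac{1}{m R} \Bigr) .
\]
If $\eta$ is small and $R$ is large, then~\eqref{eq:sandwich:X} implies that $\Delta_R / (t R'^d) \ge \rho_+^d$ on $E$, that is, $\Delta_R / q \ge 1$. Therefore, by~\eqref{eq:energy} and~\eqref{eq:errors},
\[
 \log \pr(\Delta_R / q \ge 1) \ge -\log 2 - \beta I \bigl( 1 + C_\gamma \sqrt{\eta} + C_{\gamma, \eta} \eps_R \bigr) .
\]
Again we let $R \to \infty$, and then $\eta \to 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jlm} in the remaining case]
Suppose that $-|\Omega| \le t < t_\gamma$, where $t_\gamma = -(1 - \gamma) |\Omega|$. Then
\[
 \pr(X(R \Omega) = 0) \le \pr(\Delta_R \le q) \le \pr(\Delta_R \le t_\gamma R^d) .
\]
By what we have proved, the logarithm of the right-hand side is $-(1 + o(1)) \beta R^{d + \alpha} J(t_\gamma)$. For the left-hand side, fix a small $r > 0$ and let $\sigma = (L T_r)(\cdot / R)$. By~\eqref{eq:hole}, $\kappa * \sigma = -1$ on $R \Omega$ for large $R$, and Proposition~\ref{prop:cost}(c) gives
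\[
 \log \pr(X(R \Omega) = 0) \ge -(1 + 2 r)^{d + \alpha} \beta R^{d + \alpha} J(-|\Omega|) - C_r R^d .
\]
Here $r$ is arbitrarily small. Moreover, $J(t_\gamma) \le J(t) \le J(-|\Omega|)$, and $J(t_\gamma) \to J(-|\Omega|)$ as $\gamma \to 0$ by Lemma~\ref{lem:J}. Since $\gamma$ is arbitrary, \eqref{eq:jlm} follows. None of the bounds depends on the choice of $\pr$.
\end{proof}

\subsection{The rate function of a ball}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
\emph{Step 1: formula~\eqref{eq:ball:large}.} By Getoor's formula~(\cite{Ge}),
\[
 T(x) = \frac{\cds \Gamma(\frac{d}{2})}{2^\alpha \Gamma(1 + \frac{\alpha}{2}) \Gamma(\frac{d + \alpha}{2})} \, (1 - |x|^2)_+^{\alpha / 2} ,
\]
and the value of $J(-|B|) = \frac{1}{2} \int T$ follows by integration.

The least energy of a probability measure on $\overline{B}$ is $W = \Gamma(\frac{\alpha}{2}) \Gamma(1 + \frac{s}{2}) / \Gamma(\frac{d}{2})$, and $1 / W$ is the infimum of $\form(f)$ over $f \in C_c^\infty$ with $f \ge \ind_B$, see~\cite{FOT,La}. For such $f$, every $\sigma$ in~\eqref{eq:J} satisfies $\int f \sigma \ge t - \|f\|_1$. By~\eqref{eq:dual}, $\liminf_{t \to \infty} J(t) / t^2 \ge W / 2$. Conversely, by contracting and mollifying the equilibrium measure we obtain a bounded probability density $g$ on $B$ with $D(g)$ close to $W$. The function $t (g - \ind_S / |S|)$, where $S$ is an arbitrarily large ball disjoint from $B$, shows that $J(t) \le W t^2 / 2$ for $t > 0$.

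\emph{Step 2: $\alpha < 1$.} In this case $\ind_B \in \hil$, so $J(t) \ge t^2 / (2 \form(\ind_B))$ by~\eqref{eq:dual}. For fixed small $r$, the function $-t L \chi_r / \form(\chi_r, \ind_B)$ is admissible when $|t|$ is small, and its integral over $B$ is $t$. Since $\chi_r \to \ind_B$ in $\hil$ as $r \to 0$, this gives the matching upper bound.

\emph{Step 3: $\alpha = 1$.} Let $f(x) = \chi_r((1 - r) x)$. For $x \in B$ we have $0 \le -L f(x) \le C / (r + 1 - |x|)$. Comparison with a half-space shows that $-L f(x) \sim 1 / (\pi \cds (1 - |x|))$ when both $1 - |x|$ and $r / (1 - |x|)$ tend to zero. Therefore
\[
 m_r = -\int_B L f \sim \frac{|\partial B| \log(1 / r)}{\pi \cds}
\]
as $r \to 0$. By~\eqref{eq:chi}, $\form(f) = -\int f L f = m_r + O(1)$. The function in~\eqref{eq:J:low} is a dilation of $f$ by a factor $1 + O(r)$. Hence the result follows from~\eqref{eq:J:up} and from~\eqref{eq:J:low} with $\eta$ arbitrarily small.

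\emph{Step 4: a one-dimensional profile for $\alpha > 1$.} Let $\Phi(y) = \int_y^\infty p$, where $p \in C_c^\infty(\R)$. For a unit vector $e$, the operator $-L$ maps $\Phi(x \cdot e)$ to $Q'(x \cdot e)$, where $\cds Q$ is the one-dimensional Riesz potential of $p$ of order $2 - \alpha$:
\[
 Q(y) = \frac{\Gamma(\alpha - 1) \sin \frac{\pi \alpha}{2}}{\pi \cds} \int |y - z|^{1 - \alpha} p(z) dz .
\]
We first evaluate these expressions for the non-smooth function
\[
 p(y) = \frac{\cds}{\Gamma(\alpha)} \, y^{\alpha/2 - 1} (2 - y)^{\alpha / 2} \ind_{(0, 2)}(y) ,
\]
for which $Q$ is still continuous. By a formula of P\'olya and Szeg\H{o}~(\cite{PSz}),
\[
 \int_{-1}^1 |y - z|^{1 - \alpha} (1 - z^2)^{\alpha/2 - 1} z^j dz = \frac{\pi (\alpha - 1)^j y^j}{\sin \frac{\pi \alpha}{2}} \qquad \text{for $|y| < 1$ and $j = 0, 1$.}
\]
Hence $Q(y) = t_1 - y$ on $[0, 2]$, where $t_1 = \alpha / (\alpha - 1)$. The function $Q$ is increasing on $(-\infty, 0)$ and convex on $(2, \infty)$, and a beta integral gives $Q'(2+) = -1$. Thus, $Q(y) + y$ is non-decreasing on $\R$. Further beta integrals give
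\[
 \lambda = \int p = \frac{2^{\alpha - 1} \cds \Gamma(\frac{\alpha}{2})^2}{\Gamma(\alpha)^2} \, , \qquad \int_0^\infty \Phi = \frac{\lambda \alpha}{1 + \alpha} \, , \qquad e_1 = \int p Q = \lambda t_1 - \int_0^\infty \Phi = \frac{2 \lambda t_1}{1 + \alpha} \, .
\]
We now replace $p$ by its convolution with a smooth probability density supported in $(0, \zeta)$. Then $\Phi$ is smooth and non-negative, $\Phi = \lambda$ on $(-\infty, 0]$, and $Q' \ge -1$. As $\zeta \to 0$, the numbers $Q(0)$, $\int_0^\infty \Phi$ and $\int p Q$ converge to the values found above.

\emph{Step 5: $\alpha > 1$.} For small $w > 0$ let $y = (|x| - 1) / w$, $\ph_w(x) = w^\alpha \Phi(y)$ and $\sigma_w = -L \ph_w$. After rescaling by $w$ about $x$, the function $\Phi(y)$ is bounded in $C_b^2$ uniformly in $w$, it is constant within distance $|y| - 3$ of the centre, and for bounded $y$ it converges locally uniformly to a function of one variable. Thus, by~\eqref{eq:L},
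\[
 |\sigma_w(x)| \le C_\zeta (1 + |y|)^{-\alpha} , \qquad \sup_x |\sigma_w(x) - Q'(y)| \to 0 \quad \text{as $w \to 0$.}
\]
Since $\alpha > 1$, dominated convergence gives
\[
 \int_B \sigma_w \sim |\partial B| \, w \, Q(0) , \qquad D(\sigma_w) = \form(\ph_w) = \int \ph_w \sigma_w \sim |\partial B| \, w^{1 + \alpha} \int p Q .
\]
Let $t > 0$ and $w = t / (|\partial B| t_1)$. Below, $o(1)$ refers to $t \to 0$ followed by $\zeta \to 0$. By~\eqref{eq:dual} with $\ph = \ph_w$,
\[
 J(t) \ge w^\alpha \lambda t - \int_{\R^d \setminus B} \ph_w - \frac{\form(\ph_w)}{2} = |\partial B| \, w^{1 + \alpha} \Bigl( \frac{e_1}{2} + o(1) \Bigr) .
\]
On the other hand, $(1 - \zeta) \sigma_{w'}$ is admissible for small $w'$, and its integral over $B$ is at least $t$ for some $w' = (1 + o(1)) w$. By monotonicity of $J$, this gives the matching upper bound. We conclude that $J(t) \sim \lambda t^{1 + \alpha} / ((1 + \alpha) t_1^\alpha |\partial B|^\alpha)$, which is the first case of~\eqref{eq:ball:small}.

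For $t < 0$ we use $\Phi(-y) - \lambda$ in place of $\Phi(y)$, and $w = |t| / (|\partial B| t_1)$. Then $Q'(y)$ is replaced by $Q'(-y)$. To leading order, the integral of $\sigma_w$ over $B$ changes sign and the energy remains the same. The function $\ph_w$ now vanishes outside $B$, and $\int \ph_w \sigma \ge w^\alpha \lambda |t| - \int_B (\ph_w + w^\alpha \lambda)$ for every $\sigma$ in~\eqref{eq:J}. Both bounds therefore follow as before.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{exmp}
The case $d = 2$, $s = 1$ describes classical electrons confined to a plane, which interact through the three-dimensional Coulomb potential. Here $\alpha = 1$ and $\cds = 2 \pi$. For a disc of radius $R$, Theorems~\ref{thm:jlm} and~\ref{thm:ball} give
\[
 -\log \pr(\Delta_R / q \ge 1) \sim \begin{cases}
 \dfrac{\pi \beta q^2}{2 R \log(R^2 / |q|)} & \text{if $R \log R \ll |q| \ll R^2$,} \\[2.5ex]
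 \dfrac{\pi \beta q^2}{4 R} & \text{if $q \gg R^2$,}
 \end{cases}
\]
and the disc is empty with probability $\exp(-(\frac{4 \pi}{3} + o(1)) \beta R^3)$. This is true at every temperature, whether the gas is a fluid or a crystal.
\end{exmp}

\begin{exmp}
Let $d = 1$ and $0 < s < 1$. Then
\[
 -\log \pr \bigl( X((-R, R)) = 0 \bigr) \sim \frac{\pi^{3/2} \Gamma(\frac{1 - s}{2})}{(2 - s) \Gamma(\frac{s}{2}) \Gamma(1 - \frac{s}{2})^2} \, \beta R^{2 - s} .
\]
If we put $\beta = \beta_0 / s$ and formally let $s \to 0$, the right-hand side becomes $\pi^2 \beta_0 R^2 / 4$. This agrees with the leading term of the large gap asymptotics for the $\mathrm{Sine}_{\beta_0}$ process of unit intensity, proved in~\cite{VV}.
\end{exmp}

\appendix

\section{An obstacle problem}\label{sec:obstacle}

The bound in part~(a) of the next lemma is an inequality of Lewy--Stampacchia type; for non-local operators in bounded domains, see~\cite{SV}. We need a version in the full space which conserves the total charge, so we include a proof.

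\begin{lem}\label{lem:obstacle}
For every $\ph \in C_c^\infty$ there is an admissible function $\sigma$ such that:
\begin{enumerate}[label={\rm(\alph*)}]
\item $-1 \le \sigma \le (-L \ph)_+$ and $\|\sigma\|_1 \le \|L \ph\|_1$;
\item $\psi = U \sigma - \ph$ is non-negative and integrable, and $D(\sigma) = \int \ph \sigma - \int \psi$;
\item $\frac{1}{2} D(\sigma) - \int \ph \sigma \le \frac{1}{2} D(\sigma^*) - \int \ph \sigma^*$ for every admissible $\sigma^*$.
\end{enumerate}
If $\tilde{\sigma}$ corresponds to $\tilde{\ph}$ in the same way, then $D(\sigma - \tilde{\sigma}) \le \form(\ph - \tilde{\ph})$.
\end{lem}

\begin{proof}
Let $g = -L \ph$, $f = (1 + g)_-$ and $h = (1 + g)_+$. Then $f$ is bounded and compactly supported, while $h \ge 1/2$ outside a compact set. The functional
\[
 \mathcal{F}(\psi) = \frac{\form(\psi)}{2} - \int f \psi + \int h \psi_+
\]
is strictly convex, coercive and lower semicontinuous on $\hil$, so it has a unique minimiser $\psi$. Since $\mathcal{F}(\psi_+) \le \mathcal{F}(\psi)$, we have $\psi \ge 0$. Since $\int h \psi$ is finite, $\psi$ is integrable.

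Let $\xi \in C_c^\infty$ be non-negative. Comparing $\psi$ with $\psi + \eps \xi$ and with $\psi - \eps \xi$, and letting $\eps \to 0^+$, we obtain
\[
 0 \le \form(\psi, \xi) + \int (1 + g) \xi \le \int h \xi .
\]
Hence the middle expression is equal to $\int (1 + \sigma) \xi$ for a function $\sigma$ with $0 \le 1 + \sigma \le h$. In other words, $-1 \le \sigma \le g_+$, and
\begin{equation}\label{eq:weak}
 \form(\psi, \xi) = \int (\sigma - g) \xi \qquad \text{for $\xi \in C_c^\infty$.}
\end{equation}
Apply~\eqref{eq:weak} to cut-off functions $\xi(\cdot / k)$ which increase to $1$. The left-hand side is $O(k^{-\alpha} \|\psi\|_1)$, and $\sigma_+$ is integrable. It follows that $\sigma$ is integrable and $\int \sigma = \int g = 0$. Thus, $\sigma$ is admissible, and $\|\sigma\|_1 = 2 \|\sigma_+\|_1 \le 2 \|g_+\|_1 = \|g\|_1$. This proves~(a).

By~\eqref{eq:weak}, $\psi = U(\sigma - g) = U \sigma - \ph$. The derivative of $x \mapsto \mathcal{F}(x \psi)$ vanishes at $x = 1$, so
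\[
 0 = \form(\psi) + \int (1 + g) \psi = \int (1 + \sigma) \psi .
\]
Hence $D(\sigma) = \int (\ph + \psi) \sigma = \int \ph \sigma - \int \psi$, which proves~(b). For an admissible $\sigma^*$,
\[
 D(\sigma - g, \sigma^* - \sigma) = \int \psi (\sigma^* - \sigma) = \int \psi (1 + \sigma^*) \ge 0 .
\]
Therefore, $\sigma$ is the projection of $g$ onto the convex set of admissible functions with respect to the inner product $D$. Since $D(g, \sigma^*) = \int \ph \sigma^*$, this is equivalent to~(c). The last statement holds because projections onto convex sets do not increase distances.
\end{proof}

\end{document}
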